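# Stability for the Gel'fand–Calderón problem on an arbitrary Riemannian manifold, with data on an arbitrary boundary patch

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Ω be a Lipschitz domain in any smooth Riemannian manifold of dimension at least three. We prove that the Dirichlet-to-Neumann map of −Δ+q on any open part Γ of the boundary determines a bounded potential q. The stability is logarithmic on compact subsets of Ω∪Γ and double logarithmic on all of Ω. In particular, full data give global logarithmic stability on every compact manifold. The exponent of the logarithm tends to infinity with the smoothness of the potentials, as in Novikov's theorem for full data in Euclidean space.

## 1. Introduction

### 1.1 Results

Let $(\mathcal M,g)$ be a smooth Riemannian manifold without boundary, of dimension $n\ge3$. Let $\Omega\Subset\mathcal M$ be a connected Lipschitz domain, and let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. Every compact connected manifold with nonempty smooth boundary arises as such an $\overline\Omega$.

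Fix $M>0$. A complex potential $q$ is *admissible* if $\|q\|_{L^\infty}\le M$ and the Dirichlet realization of $-\Delta_g+q$ has an inverse of norm at most $M$ on $L^2(\Omega)$. Let $q_1,q_2$ be admissible, with Dirichlet-to-Neumann maps $\Lambda_1,\Lambda_2$. Suppose that, for some $\varepsilon>0$,
$$|\langle(\Lambda_1-\Lambda_2)f,f'\rangle|\le\varepsilon\|f\|_{H^{1/2}}\|f'\|_{H^{1/2}}\quad\text{for all }f,f'\text{ supported in }\Gamma .$$
Put $N=\log(3+\varepsilon^{-1})$.

**Theorem 1.**

(a) If $\chi\in C^\infty(\mathcal M)$ and $\operatorname{supp}\chi\cap\partial\Omega\subset\Gamma$, then
$$\|\chi(q_1-q_2)\|_{H^1(\Omega)^*}\le CN^{-\sigma}.$$
If $\Gamma=\partial\Omega$, one may take $\chi=1$.

(b) For every $\Gamma$,
$$\|q_1-q_2\|_{H^1(\Omega)^*}\le C\big(\log(1+N)\big)^{-\sigma}.$$
In particular, the data on $\Gamma$ determine $q\in L^\infty(\Omega)$.

The constants $C,\sigma>0$ depend only on $g,\Omega,\Gamma,M$ and, in (a), on $\chi$.

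**Theorem 2.** Let $\mathcal K\subset\Omega\cup\Gamma$ be compact, let $\mathcal W$ be a neighbourhood of $\Gamma$ in $\mathcal M$, and let $\alpha>0$. There is an integer $m$, and for each $M'$ a constant $C$, with the following property. Suppose that $q_1,q_2$ extend to $\mathcal M$ with $|q_j|\le M$, $\|q_j\|_{C^m}\le M'$, and $q_1=q_2$ on $\mathcal W\setminus\Omega$. Then
$$\|q_1-q_2\|_{L^\infty(\mathcal K)}\le CN^{-\alpha}.$$

The condition on $\mathcal W\setminus\Omega$ holds, for example, for potentials supported in $\Omega$, as assumed in [No].

The logarithmic form of these estimates is optimal. By Mandache's examples in the Euclidean ball [Ma], the bound in Theorem 1(a) cannot decay faster than every power of $N$, and $m$ must grow with $\alpha$ in Theorem 2.

### 1.2 Previous results

*Euclidean full data.* Uniqueness goes back to Sylvester and Uhlmann [SU], and logarithmic stability to Alessandrini [A]. Novikov [No] obtained the exponent $m-3$ for $W^{m,1}$ potentials in dimension three.

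*Manifolds.* On admissible manifolds, which are conformal to subsets of certain products, uniqueness is due to [DKSU] and double logarithmic stability to Caro and Salo [CS]. Logarithmic estimates are known for the Painlevé–Liouville class [DKN]. For recent work on uniqueness of potentials, see [UW2, CJLT].

*Partial data.* Uniqueness holds under geometric conditions on the measurement sets [KSU, I]. A local result near the measured boundary is given in [UW1]. The stability estimates of [HW1, CDR] also require geometric conditions, and are double logarithmic. A single logarithm is known when the unmeasured boundary is flat or spherical [HW2], or when the coefficient is known near the whole boundary (see [AK]). Heck and Wang [HW2] expected a single logarithm in general. Whether the second logarithm is necessary is recorded as open in [BR].

*Arbitrary patches.* A September 2026 preprint of OpenAI [O] proves uniqueness of a smooth metric from any patch, for the equation without potential. Uniqueness of a real-analytic metric and potential is proved in [CLLT]. Both results are qualitative.

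### 1.3 What is new

To my knowledge, Theorem 1 is the first stability estimate of any explicit modulus for general potentials in either of two settings:

- on a general manifold, even with full data;
- from an arbitrary patch without knowledge of the potential near the boundary, even in $\mathbb R^n$.

It shows that the second logarithm is unnecessary away from the unmeasured boundary. The uniqueness statement for bounded potentials also appears to be new. Theorem 2 extends the phenomenon found in [No] to both settings.

The metric is assumed known, and the exponents are not computed. I do not decide whether the second logarithm in (b) is needed at the unmeasured boundary itself.

### 1.4 Method

We study a kernel $K(x,y)$ that solves the first equation in $x$ and the second in $y$. This mixed Green kernel, its extension from a cross, and the transfer of solutions by its flux appear in [O]. We use no result of that paper.

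For logarithmic stability, $K$ must be continued to distance $\rho$ from the diagonal while losing only a power of $\rho$ in $|\log\varepsilon|$. We do this in one step, by Hörmander's $L^2$ method [H1], with a weight built from the distance function of a negatively curved conformal metric (§§4–5). An identity of Pestov type (cf. [PS]) for $\Delta_x-\Delta_y$ then shows that $K$ is less singular than a dipole (§6). This forces the potentials to be close (§7).

Unlabelled norms, and norms labelled by a set, are $L^2$ norms.

## 2. Reduction to a propagation step

We may assume that $N$ is large. Fix a nonempty compact set $\Gamma_0\subset\Gamma$ and put $\Omega_t=\Omega\cup\{\operatorname{dist}(\cdot,\Gamma_0)<t\}$. Extend $q_1,q_2$ to $\Omega_t$ by zero or, for Theorem 2, by their common extension.

For some small $t$ depending only on the data, the Dirichlet inverses $G_j$ of $L_j=-\Delta_g+q_j$ on $\Omega_*:=\Omega_t$ exist and are uniformly bounded. Otherwise there are $t_\nu\to0$, extended admissible potentials $q^\nu$, and $u_\nu\in H^1_0(\Omega_{t_\nu})$ with $\|u_\nu\|=1$ and $\|(-\Delta+q^\nu)u_\nu\|\to0$. Weak limits $u,q$ satisfy $u\in H_0^1(\Omega)$, $\|u\|=1$ and $(-\Delta+q)u=0$. Then $(-\Delta+q^\nu)u=(q^\nu-q)u\to0$ in $H^{-1}(\Omega)$, and admissibility gives $u=0$, a contradiction. We also take $t$ so small that traces on $\partial\Omega$ of functions in $H_0^1(\Omega_*)$ are supported in $\Gamma$.

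On functions of $(x,y)$, let $L_1$ act in $x$ and $L_2$ in $y$. Put
$$Dv=(L_1v,L_2v),\qquad D'(\omega_1,\omega_2)=L_1\omega_2-L_2\omega_1 .$$
Testing against products shows that $D'Dv=0$ for $v\in H^2_{\rm loc}$. Since $L_1+L_2$ is elliptic, $v$ and $Dv$ control $v$ in $H^2_{\rm loc}$.

**Definition.** Let $B\Subset\Omega_*$ be a ball. An *$h$-kernel over $B$* is an $H^2_{\rm loc}$ function $K$ on
$$\{(x,y)\in\Omega_*^2:\ x\in B\text{ or }y\in B,\ \operatorname{dist}(x,y)>h\}$$
with these properties:

1. (Dirichlet condition.) For almost every $y\in B$, $K(\cdot,y)$ agrees outside a compact set with a function in $H^1_0(\Omega_*)$. The same holds with $x,y$ exchanged.
2. $\|DK\|\le e^{-1/h}$.
3. $\|K-G_1\|_{\{y\in B\}}+\|K-G_2\|_{\{x\in B\}}\le h$.

An $h$-kernel restricts to an $h$-kernel over any smaller ball.

Take a small ball $B^0$ with $30B^0\subset\Omega_*\setminus\overline\Omega$. For $\phi,\phi'\in L^2(30B^0)$, Alessandrini's identity gives
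$$\Big|\int\phi'\,(G_1-G_2)\phi\Big|=\Big|\int_\Omega(q_2-q_1)\,G_1\phi\,G_2\phi'\Big|\le C\varepsilon\|\phi\|\|\phi'\| .$$
There the kernel $G_1-G_2$ solves the common equation in each variable. So it and its first derivatives are $O(\varepsilon)$ on $2B^0\times2B^0$. Choose $\zeta\in C_c^\infty(2B^0)$ equal to $1$ on $B^0$, and set
$$K=G_2\ \text{ for }x\in B^0,\qquad K=G_1+\zeta(x)(G_2-G_1)\ \text{ for }y\in B^0 .$$
This is an $h_0$-kernel over $B^0$, with $h_0=2/N$.

**Proposition 3.** There are $r_0,\delta,\theta\in(0,\frac14)$ and $A\ge1$ with the following property. Let $B$ be a ball of radius $r\le r_0$ with $30B\subset\Omega_*$. Let $h\le r^A$, and let $K$ be an $h$-kernel over $B$. Then there is an $h^\theta$-kernel $K'$ over $(1+\delta)B$ that equals $K$ when $x$ or $y$ lies in $\frac18B$. Moreover,
$$\|q_1-q_2\|_{H^{-1}((1+\delta)B)}\le h^\theta .$$

*Proof of Theorem 1.* Consider chains of balls $B^0,B^1,\dots$ of radii $r_i\le r_0$, with $30B^i\subset\Omega_*$ and $B^{i+1}\subset(1+\delta)B^i$. Proposition 3 applies along the chain with $h_i=h_0^{\theta^i}$, as long as $h_i\le r_i^A$.

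For (a), choose $\Gamma_0\supset\operatorname{supp}\chi\cap\partial\Omega$. Finitely many fixed chains cover $\operatorname{supp}\chi\cap\overline\Omega$. Now use a partition of unity and an extension operator for $H^1(\Omega)$, recalling that $q_1=q_2$ outside $\Omega$.

For (b), the cone condition shows that each point of $\Omega$ at distance at least $t$ from $\partial\Omega$ is the last centre of a chain of length $O(\log(1/t))$, with radii at least $ct$. Along it, $\theta^i\ge t^{C_1}$. Take $t=(\log N)^{-1/(2C_1)}$. Then $h_i\le\exp(-c\sqrt{\log N})$, which is smaller than every power of $t$. A partition of unity costs only a power of $t$. The remaining boundary layer has volume $O(t)$ and contributes $O(t^{1/2})$. ∎

Sections 3–7 prove Proposition 3.

## 3. Conventions and unique continuation

Use normal coordinates at the centre of $B$, and rescale $g,q_j,G_j,K$ so that $B=B_1$, where $B_a=\{|x|<a\}$. For small $r_0$, the metric on $B_{30}$ is close to Euclidean in any fixed $C^l$ norm, and the potentials are small.

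We write $a\lesssim b$ for $a\le r^{-C}b$. The constant $A$ is chosen last. Thus $h$ is as small as we wish, and any fixed positive power of $h$ absorbs a factor $\lesssim1$. Put
$$X_a^\rho=\{(x,y)\in\Omega_*^2: x\in B_a\text{ or }y\in B_a,\ |x-y|>\rho\},\qquad Y_a^\rho=X_a^\rho\cap(B_a\times B_a).$$
The condition $|x-y|>\rho$ counts as true if one point is outside the chart.

If $y\in B_2$, $\rho\le1$, and $\phi$ vanishes on $B(y,\rho)$, then
$$|G_j\phi(y)|\lesssim\rho^{(3-n)/2}\|\phi\|,\qquad \sup_{B(y,\rho/2)}|\nabla G_j\phi|\lesssim\rho^{-n}\|\phi\|. \tag{1}$$
This follows from interior estimates and the embedding $H^2\subset L^{2n/(n-3)}$ (with $L^\infty$ for $n=3$). Consequently
$$\|K\|_{X_1^\rho}\lesssim\rho^{(3-n)/2}\qquad(\sqrt h\le\rho\le1). \tag{2}$$

We use the standard propagation of smallness for $L=-\Delta+q$ (see [ARRV]). If $O$ is connected and open, $O_0\subset O$ is nonempty and open, and $O_1\Subset O$, there are $C,\Lambda$ such that
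$$\|u\|_{H^2(O_1)}\le Ce^{\Lambda t}\big(\|u\|_{O_0}+\|Lu\|_O\big)+Ce^{-t}\|u\|_O\qquad(t\ge0). \tag{3}$$
For concentric balls $O_0,O_1,O$ of radii $R_0<R_1<R$, any
$$\Lambda>(R_0^{-1}-R_1^{-1})/(R_1^{-1}-R^{-1})$$
works. To see this, apply the Carleman estimate with weight $e^{\tau/|x|}$ [H2, §28.2], cutting off just inside the radii $R_0$ and $R$. In particular, $\Lambda$ can be made arbitrarily small by taking $R_1$ close to $R_0$. Summing squares over a basis extends (3) to functions with values in a Hilbert space.

**Lemma 4.** Fix $\frac14<a'<a\le2$. There are $\kappa,c>0$ such that the following holds for $h^\kappa\le\rho\le c$. Let $F$ be defined on $Y_a^\rho$ and vanish for $x\in B_{1/8}$. If $\|F\|\le\exp(h^{-1/8})$ and $\|DF\|\le\exp(-h^{-1/2})$, then $\|F\|_{Y_{a'}^{2\rho}}\le h$.

*Proof.* Each point of $Y_{a'}^{2\rho}$ is joined to $\{x\in B_{1/8}\}$ by a chain of $O(\log(1/\rho))$ balls whose fourfold dilates lie in $Y_a^\rho$. First move $x$ away from $y$, with radii comparable to $|x-y|$. Then use boundedly many balls of fixed size.

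Iterating the three-ball inequality for $L_1+L_2$ gives a Hölder exponent at least $\rho^C\ge h^{1/8}$. Summing over a cover bounds the norm by $\rho^{-C}\exp(h^{-1/8}-h^{-3/8})\le h$. ∎

## 4. A quantitative Hartogs theorem

### 4.1 Geometry

Let $\Sigma=\{\frac1{10}<|x|<10\}$ and $z=x/|x|^2$. On $\Sigma$, the metric $|x|^{-4}g$ is close to $dz^2$. Extend it to a metric $\hat g$ on $\mathbb R^n_z$ that is close to $dz^2$ and equals it for $|z|\ge12$. We still denote points of this space by $x,y$. For a large parameter $k$, put
$$s=\tfrac12|z|^2=S(|x|),\qquad S(t)=\frac1{2t^2},\qquad g_k=e^{2ks}\hat g .$$
The sectional curvature of $g_k$ on a plane $\Pi$ is
$$e^{-2ks}\big(\sec_{\hat g}\Pi-k\operatorname{tr}_\Pi\operatorname{Hess}_{\hat g}s-k^2|(\nabla s)^{\perp\Pi}|_{\hat g}^2\big)<0 .$$
Thus $g_k$ is a Cartan–Hadamard metric. Its distance $d(x,y)$ is convex on the product, and $d^2$ is smooth. For $x,y\in\Sigma$ and $s_+=\max(s(x),s(y))$,
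$$c\min(|x-y|,k^{-1})\,e^{ks_+}\le d(x,y)\le C|x-y|\,e^{ks_+}. \tag{4}$$
For the upper bound, use the straight segment in the coordinate $z$. For the lower bound, consider a path near the endpoint at which $s=s_+$.

We also need a version that is Euclidean at infinity. Let $\pi$ be smooth and nondecreasing, with $\pi(t)=t$ for $t\le101$ and $\pi$ constant for $t\ge102$. Put
$$\tilde g=e^{2k\pi(s)}\hat g,\qquad p=\int_0^se^{2k\pi(t)}\,dt .$$
Then
$$\operatorname{Hess}_{\tilde g}p=e^{2k\pi}\big(\operatorname{Hess}_{\hat g}s+k\pi'|\nabla s|_{\hat g}^2\,\hat g\big)\ge\tfrac12\tilde g .$$
The same computation without truncation shows that the sublevel sets of $s$ are $g_k$-convex.

In §§4.2–4.3, norms and derivatives refer to $\tilde g\oplus\tilde g$. The indices $1,2$ denote the variables $x,y$, and $f_{ij}$ denotes a block of $\operatorname{Hess}f$, with the Hilbert–Schmidt norm.

### 4.2 The weight

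The $L^2$ estimate needs extra structure where a partial gradient of the weight vanishes. Property (ii) supplies it.

**Lemma 5.** There are $H=e^{Ck}$ and a smooth $f\ge0$ on $\mathbb R^n\times\mathbb R^n$ such that:

(i) $\operatorname{Hess}f\ge H^{-1}$, and $|\nabla^jf|\le H$ for $j=2,3,4$.

(ii) Wherever $\min_j|\nabla_jf|\le H^{-1}$,
$$2|f_{12}(Z_1,Z_2)|\le\tfrac18\big(f_{11}(Z_1,Z_1)+f_{22}(Z_2,Z_2)\big).$$

(iii) $d-2\le f\le2d+50$ on $\Sigma^2$.

*Proof.* On $\{s\le100\}^2$, mollify the convex function $\sqrt{1+d^2}$ in the coordinates $z$ at scale $\epsilon_1$, as in [GW]. Its Lipschitz constant and the derivatives of the Christoffel symbols are $e^{O(k)}$. So the Hessian of the result is at least $-\epsilon_1e^{O(k)}$. Add $\sqrt{\epsilon_1}\,(p(x)+p(y))$ and take $\epsilon_1=e^{-Ck}$. We obtain a convex $\tilde d\ge\frac12$ with $|\tilde d-d|\le2$, whose derivatives through order four are $e^{O(k)}$.

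Let $\lambda=e^{-100k}$. Choose $\ell=\Theta(p)$, where $\Theta$ is smooth, convex and eventually affine, $\Theta'\ge\lambda$, and the derivatives of $\Theta$ are $e^{O(k)}$. We can arrange that
$$\ell\ge20,\qquad \ell\le21\ \text{ on }\{s\le50\},\qquad \ell\ge4\sup\tilde d\ \text{ on }\{s\ge99\}.$$
Then $\operatorname{Hess}\ell\ge\lambda/2$ and $|\nabla\ell|^2\le e^{O(k)}\ell$. Choose $\epsilon_2=e^{-Ck}$ with $\epsilon_2\ell\le\lambda$ on $\{s\le100\}$.

For positive $t_i$, let $R(t_0,t_1,t_2)=\mathbb E\max_i\xi_it_i$. Here the $\xi_i$ are independent, with a smooth bump density on $[1,1+\epsilon_2]$. The function $R$ is smooth, convex and homogeneous of degree one, and
$$|\partial^\beta R|\le C_\beta\,\epsilon_2^{-|\beta|}(\max t_i)^{1-|\beta|}.$$
Its first derivatives $R_i$ are nonnegative, with $\sum R_i\ge1$. Call $t_i$ *active* if $(1+\epsilon_2)t_i\ge\max_jt_j$. Locally, $R$ does not depend on inactive arguments. Define
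$$f=R\big(\tilde d(x,y),\ell(x),\ell(y)\big)+\mu\,(p(x)+p(y)).$$
Outside $\{s<99\}^2$ the first argument is inactive, and we replace it by $1$.

In what follows, the $O(k)$ bounds do not depend on $\mu$. We take $\mu=e^{-Ck}$ with $C$ large, and then $H\ge\mu^{-3}$. Properties (i) and (iii) follow from the construction and the chain rule. To prove (ii), assume by symmetry that $|\nabla_1f|\le\mu^3$.

Suppose first that $\tilde d$ is inactive. Then $\nabla_1f=(R_1\Theta'+\mu)\nabla p(x)$, so $|\nabla p(x)|\le\mu^2$. Hence $f_{12}=R_{12}\nabla\ell(x)\otimes\nabla\ell(y)$ has norm at most $\mu^2e^{O(k)}$. Since $f_{jj}\ge\mu/2$, (ii) follows.

Suppose now that $\tilde d$ is active. Then $d\ge8$. Let $\partial$ be the derivative at $x$ along the unit speed $g_k$-geodesic from $y$ to $x$. This geodesic stays in $\{s\le99\}$. Convexity gives
$$\partial\tilde d\ge\frac{\tilde d(x,y)-\tilde d(y,y)}d\ge\frac12,\qquad \partial\ell(x)\ge\frac{\ell(x)-\ell(y)}d+\frac{\lambda d}4 .$$
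If $\ell(x)$ is active, then $\ell(y)-\ell(x)\le\lambda$, so $\partial\ell(x)\ge\lambda$. Otherwise $R_1=0$. In both cases
$$\mu^3\ge\partial f\ge\tfrac12R_0+\lambda R_1-\mu e^{O(k)} .$$
Thus $R_0+R_1\le\mu e^{O(k)}$ and $R_2\ge\frac12$.

A nonnegative function $u$ on a unit ball satisfies $|\nabla u|\le C(u+\sqrt{u\sup|\nabla^2u|})$ at the centre. Therefore $|\nabla R_0|+|\nabla R_1|\le\sqrt\mu\,e^{O(k)}$. Euler's identity $\sum t_iR_{i2}=0$ gives the same bound for $R_{22}$. Hence
$$\operatorname{Hess}f=\mathsf E+R_2\operatorname{Hess}\ell(y),\qquad0\le\mathsf E\le\sqrt\mu\,e^{O(k)} .$$
The second term is at least $\lambda/4$ in the $y$ directions. The Cauchy–Schwarz inequality for $\mathsf E$ now gives (ii). ∎

### 4.3 The $L^2$ estimate

We may enlarge $H$. Let $\tilde L_j=-\Delta_{\tilde g}+V_j$ with $|V_j|\le H$, and define $\tilde D,\tilde D'$ accordingly. Write $\|u\|_\tau=\|e^{\tau f}u\|$.

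**Lemma 6.** Let $\tau\ge H^{12}$.

(a) $\|v\|_\tau\le\|\tilde Dv\|_\tau$ whenever both sides are finite.

(b) If $\|\omega\|_\tau$ and $\|\tilde D'\omega\|_\tau$ are finite, there is $v$ with
$$\|v\|_\tau\le\|\tilde Dv\|_\tau\le\|\omega\|_\tau,\qquad\|\omega-\tilde Dv\|_\tau\le\|\tilde D'\omega\|_\tau .$$

*Proof.* Put $\Phi=\tau f$ and $P_j=e^\Phi\Delta_je^{-\Phi}$. For real $u=(u_1,u_2)\in C_c^\infty$,
$$\|P_1u_1+P_2u_2\|^2+\|P_2^*u_1-P_1^*u_2\|^2=\sum_{i,j}\|P_i^*u_j\|^2+\mathcal C(u), \tag{5}$$
where $\mathcal C(u)=\sum_{i,j}([P_i^*,P_j]u_j,u_i)$. We claim that
$$\mathcal C(u)\ge\tau^2H^{-2}\|u\|^2 . \tag{6}$$

*The commutators.* Put $a_j=\nabla_ju_j$, $b_j=u_j\nabla_j\Phi$ and $Z=a-b$. The usual Carleman computation gives
$$([P_j^*,P_j]u_j,u_j)=\int8\Phi_{jj}(a_j,a_j)+8\Phi_{jj}(b_j,b_j)-2(\Delta_j^2\Phi)u_j^2 .$$
Next, $P_1^*=\operatorname{tr}(\nabla_1+\nabla_1\Phi)^2$ and $P_2=\operatorname{tr}(\nabla_2-\nabla_2\Phi)^2$. Derivatives in different variables commute, so the commutator of these two first-order factors is $-2\Phi_{12}$. Expanding gives
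$$\begin{aligned}([P_1^*,P_2]u_2,u_1)=\int\ &8\Phi_{12}(Z_1,Z_2)-8|\Phi_{12}|^2u_1u_2+2(\Delta_1\Delta_2\Phi)u_1u_2\\&+4u_2\langle\nabla_1\Delta_2\Phi,Z_1\rangle+4u_1\langle\nabla_2\Delta_1\Phi,Z_2\rangle .\end{aligned}$$
The other mixed term is the same.

Split $\operatorname{Hess}f=\mathsf A+\mathsf B$ into its diagonal and off-diagonal blocks. Put $Q_0=\mathsf A(a,a)+\mathsf A(b,b)$ and $Q=Q_0+\mathsf B(Z,Z)$. Then
$$\mathcal C(u)=\int8\tau Q-16\tau^2|f_{12}|^2u_1u_2+O(\tau H)(|a|+|b|+|u|)|u| .$$

*Positivity.* Consider the pointwise inequality
$$Q-2\vartheta\,\mathsf A(a,b)\ge H^{-2}Q_0 . \tag{7}$$
For $\vartheta=1-H^{-2}$ it holds everywhere, because $\mathsf B\ge-\vartheta\mathsf A$ by Lemma 5(i). For $\vartheta=-\frac12$ it holds wherever Lemma 5(ii) applies, since the left side is then at least $Q_0/4$. At such points it also holds for all intermediate $\vartheta$.

So (7) holds everywhere for a Lipschitz function $\vartheta$, with $|\nabla\vartheta|\le CH^2$, that equals $-\frac12$ on
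$$U=\{\min_j|\nabla_jf|\le(2H)^{-1}\}$$
and equals $1-H^{-2}$ where $\min_j|\nabla_jf|\ge H^{-1}$. Integration by parts gives
$$2\int\vartheta\,\mathsf A(a,b)=-\tau\sum_j\int\vartheta|f_{jj}|^2u_j^2+O(H^3)\|b\|\|u\| .$$
Therefore
$$\begin{aligned}\mathcal C(u)\ge{}&8\tau H^{-3}(\|a\|^2+\|b\|^2)-C\tau H^3(\|a\|+\|b\|+\|u\|)\|u\|\\&+\tau^2\int\Big(-8\vartheta\sum_j|f_{jj}|^2u_j^2-16|f_{12}|^2u_1u_2\Big).\end{aligned}$$

On $U$ we have $f_{12}=f_{11}^{1/2}\,\mathsf N\,f_{22}^{1/2}$, where $\mathsf N$ has operator norm at most $\frac18$. Hence $|f_{12}|^2\le|f_{11}||f_{22}|/64$, and the last integrand is at least $3H^{-2}|u|^2$. Off $U$ it is at least $-CH^2|u|^2$, while $|b|^2\ge\tau^2|u|^2/(4H^2)$. Since $\tau\ge H^{12}$, Young's inequality gives (6).

*Extension of the estimates.* By (5), (6) and $\|P_1v\|^2\ge\mathcal C(v,0)$, we have coercive estimates for pairs and for functions, with constant $\tau/H\ge H^{11}$. They extend to complex functions and absorb the potentials.

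They also extend to $u\in L^2$ whose images under the relevant operators lie in $L^2$. Both systems are elliptic, so $u\in H^2_{\rm loc}$. At radius $R$, their coefficients of orders one and zero are $O(R)$ and $O(R^2)$. Interior estimates on balls of radius $1/R$ show that $R^{-1}\nabla u\to0$ in $L^2$ on the annulus between radii $R$ and $2R$. So commutators with cutoffs at scale $R$ tend to zero. This proves (a).

*Solvability.* Project $\omega$ orthogonally, in $\|\cdot\|_\tau$, onto the closure of $\tilde D(C_c^\infty)$. By (a), the projection is $\tilde Dv$ for some $v$ satisfying the first two bounds. The remainder $\gamma=\omega-\tilde Dv$ satisfies
$$\tilde D'\gamma=\tilde D'\omega,\qquad\sum_j(P_j^*-\overline V_j)(e^\Phi\gamma_j)=0 .$$
Apply the estimate for pairs to $u=e^\Phi(\gamma_2,-\gamma_1)$. ∎

### 4.4 The extension lemma

We return to the original operators. Put $\Sigma_1=\{\frac13\le|x|\le3\}$ and $d_1=\max_{\Sigma_1^2}d$. By (4), $d_1\le Ce^{9k/2}$.

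**Lemma 7.** There is $H_1=e^{Ck}$ with the following property. Let $1\le d_0\le d_1$ and $\tau_1\ge H_1$. Let $\omega,\beta,\beta'$ be supported in $\Sigma_1^2$, with $D'\omega=\beta+\beta'$ and
$$\|\omega\|,\|\beta\|\le1,\qquad\operatorname{supp}\beta\subset\{d\le d_0\},\qquad\|\beta'\|_{H^{-1}}\le e^{-H_1\tau_1}.$$
Then there is $v\in H^2_{\rm loc}(\Sigma^2)$ such that
$$\|v\|_{\{d\ge60d_0\}}\le e^{H_1},\qquad\|\omega-Dv\|_{\{d\ge60d_0\}}+\|v\|_{\{d\ge60d_1\}}\le H_1e^{-\tau_1}.$$

*Proof.* Solve $(\Delta_x+\Delta_y)w=\beta'$ in $H_0^1(\Sigma^2)$. Multiply $w$ by a fixed compactly supported cutoff equal to $1$ near $\Sigma_1^2$, and put $\omega^*=\omega+(-w,w)$. Then $\omega^*-\omega$ and $D'\omega^*-\beta$ are $O(e^{-H_1\tau_1})$ in $L^2$.

On $\Sigma$, write $\tilde g=e^{2\varphi}g$. Then
$$L_j=e^{(n+2)\varphi/2}\,\tilde L_j\,e^{-(n-2)\varphi/2},\qquad|V_j|\le e^{O(k)} .$$
Extend $V_j$ by zero. Multiplication by products of these conformal factors carries $D,D'$ to $\tilde D,\tilde D'$ and changes norms by $e^{O(k)}$. We make this identification.

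Put $f_i=2d_i+50$. For $H^{12}\le\tau\le\tau_1$, Lemma 6(b) gives $v_\tau$ with
$$\|v_\tau\|_\tau\le e^{O(k)+\tau f_1},\qquad\|\omega^*-\tilde Dv_\tau\|_\tau\le e^{O(k)+\tau f_0}.$$
The small errors are absorbed because $f\le H_1/2$ on $\Sigma^2$ for large $H_1$. Since $f\ge0$, Lemma 6(a) gives
$$\|v_{\tau+1}-v_\tau\|_\tau\le e^{O(k)+(\tau+1)f_0}.$$
On $\Sigma^2\cap\{d\ge60d_i\}$ we have $f\ge f_i+1$. Thus on $\{d\ge60d_0\}$, the difference $v_{\tau+1}-v_\tau$ has norm at most $e^{O(k)+f_0-\tau}$.

Sum in unit steps from some $\tau_0\in[H^{12},H^{12}+1)$ to $\tau_1$. This bounds $v=v_{\tau_1}$ on that set by $\exp(e^{O(k)})$. The other two bounds follow from the estimates at $\tau=\tau_1$. ∎

## 5. Extending the kernel

We first extend $K$ far from the diagonal. Let $E=\Omega_*\setminus\overline B_2$.

**Lemma 8.** There are $b\in(1,\frac{11}{10})$ and a function $K^\flat$ on
$$X_{1/2}^{\sqrt h}\cup(B_b\times E)\cup(E\times B_b)$$
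that equals $K$ on the first set and has norm $\lesssim1$ on the other two. It satisfies the Dirichlet condition, and $\|DK^\flat\|\le e^{-c/h}$.

*Proof.* By symmetry it suffices to treat $B_b\times E$. Fix $x_*$ with $|x_*|=\frac34$. The set $O=B_2\setminus\overline B(x_*,\frac25)$ is connected and contains $B_{1/4}$. Let $\zeta=0$ on $B_{3/2}$ and $\zeta=1$ outside $B_{7/4}$.

By (3), $[L_2,\zeta]u\in L^2(B_{7/4})$ is a bounded linear function of the triple
$$\big(e^{\Lambda t}u|_{B_{1/4}},\ e^{\Lambda t}L_2u|_O,\ e^{-t}u|_O\big),$$
uniformly in $t$. Extend this function by orthogonal projection to the sum of the three $L^2$ spaces. Its first component gives an operator $S_t:L^2(B_{1/4})\to L^2(B_{7/4})$ of norm at most $Ce^{\Lambda t}$, with
$$\|[L_2,\zeta]u-S_t(u|_{B_{1/4}})\|\le Ce^{\Lambda t}\|L_2u\|_O+Ce^{-t}\|u\|_O .$$

For $x\in B(x_*,\frac13)$, define
$$K_t(x,\cdot)=G_2S_t\big(K(x,\cdot)|_{B_{1/4}}\big)\quad\text{on }E .$$
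Then $L_2K_t=0$, and the Dirichlet condition holds. For $x\in B(x_*,\frac14)$, the function $u=K(x,\cdot)$ satisfies $\zeta u=G_2([L_2,\zeta]u+\zeta L_2u)$. Hence, for $0\le t\le((\Lambda+1)h)^{-1}$,
$$\|K_t\|\lesssim e^{\Lambda t},\qquad\|L_1K_t\|\lesssim e^{-t},\qquad\|K_t-K\|_{B(x_*,1/4)\times E}\lesssim e^{-t}.$$

Choose $\delta_1>0$ so that (3) holds for the radii $\frac14<\frac14+\delta_1<\frac13$ with a constant $\Lambda'\le1/(2\Lambda+2)$. Apply it to $K_{t+1}-K_t$, with $(\Lambda+1)t$ in place of $t$. On $B(x_*,\frac14+\delta_1)\times E$ this gives $\|K_{t+1}-K_t\|\lesssim e^{-t/2}$. Sum up to the largest permitted integer $t$. We obtain a function $K^{x_*}$ of norm $\lesssim1$ on that set. Both $DK^{x_*}$ and $(K^{x_*}-K)|_{B(x_*,1/4)\times E}$ are $O(e^{-c/h})$.

Finitely many balls $B(x_*,\frac14+\delta_1)$, together with $B_1$, cover some $\overline B_b$ with $b>1$. Each of these balls meets $B_1$ in a convex set. By (3), $K^{x_*}-K=O(e^{-c/h})$ in $H^1_xL^2_y$ on its compact subsets. If two of the balls intersect, their intersection is convex and contains the midpoint of their centres, which lies in $B_1$. So the same bound holds for the difference of the two extensions.

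Glue the extensions and $K$ by a partition of unity in $x$, giving $K$ the weight $1$ on $B_{1/2}$. The commutator errors involve only these differences. ∎

**Proposition 9.** There are $b_3>1$ and $\kappa,c,C>0$ with the following property. For $h^\kappa\le\rho\le c$, there is a function $K^\rho$ on $X_{b_3}^\rho$ that satisfies the Dirichlet condition, equals $K$ on $X_{1/8}^\rho$, and obeys
$$\|K^\rho\|\lesssim\exp(\rho^{-C}),\qquad\|DK^\rho\|\le\exp(-h^{-2/3}).$$

*Proof.* Fix $1<b_3<b_2<b_1<b_0<b$. Put $\gamma=\frac12(S(b_2)-S(b_1))\in(0,\frac14)$, and define $k$ by $\rho=e^{-\gamma k}$. Thus $e^{O(k)}=\rho^{-O(1)}$. Take $\kappa$ so small that $H_1\le h^{-1/8}$ and $e^{-5k}\ge\sqrt h$.

Choose $\psi\in C_c^\infty(\frac13<|x|<3)$ equal to $1$ near $\{\frac12\le|x|\le2\}$, and put $\xi=1-\psi(x)\psi(y)$. Then $\xi K^\flat$ is defined on all of $X_b^{\sqrt h}$. Choose a cutoff $\eta$ on $\Sigma^2$, with derivatives $e^{O(k)}$, that is supported in $X_{b_0}^{2e^{-5k}}$ and equals $1$ on $X_{b_1}^{3e^{-5k}}$. Set
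$$\omega=\eta[D,\xi]K^\flat .$$
This is supported in $\Sigma_1^2$. Since $D'D=0$, we have $D'\omega=\beta+\beta'$, where
$$\beta=[D',\eta][D,\xi]K^\flat,\qquad\beta'=-\eta[D',\xi]DK^\flat .$$
By (2), Lemma 8 and interior estimates, $\|\omega\|+\|\beta\|\lesssim e^{O(k)}$ and $\|\beta'\|_{H^{-1}}\le e^{-c/h}$. On $\operatorname{supp}\beta$, either $|x|,|y|\ge b_1$ or $|x-y|\le3e^{-5k}$. By (4), $d\le d_0:=Ce^{kS(b_1)}$ there.

Normalize $\omega$ and apply Lemma 7 with $\tau_1=h^{-3/4}$. Call a quantity *tiny* if it is $O(\exp(-ch^{-3/4}))$. On $\mathcal T=\Sigma^2\cap X_{b_2}^{\rho/2}$ we have $\eta=1$ and
$$d\ge c\rho e^{kS(b_2)}=ce^{\gamma k}e^{kS(b_1)}\ge60d_0 .$$
So $\|v\|_{\mathcal T}\lesssim\exp(\rho^{-C})$, and $\omega-Dv$ is tiny on $\mathcal T$.

Where in addition $\min(|x|,|y|)<\frac15$, we have $d\ge c\rho e^{25k/2}\ge60d_1$, so $v$ is tiny. On $\{\frac1{10}<|x|<b_2,\ 4<|y|<10\}$ we have $\omega=0$. Hence (3), applied in $x$, shows that $v$ is tiny on compact subsets of this set. The same holds with $x,y$ exchanged. Interior estimates give the corresponding $H^1$ bounds.

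Choose $\psi_1\in C_c^\infty(\frac18<|x|<8)$ equal to $1$ on $\{\frac16\le|x|\le6\}$. Put $\Psi=\psi_1(x)\psi_1(y)$ and $K^\rho=\xi K^\flat-\Psi v$. Then
$$DK^\rho=\xi DK^\flat+\Psi(\omega-Dv)-[D,\Psi]v$$
is tiny on $X_{b_3}^\rho$. The other assertions follow from the construction. ∎

## 6. The size of the kernel near the diagonal

**Lemma 10.** There are $c,C>0$ such that the following holds for all large $k$ and all $t>0$. If $F\in H^2$ has compact support in $\{\frac12<|x|,|y|<2,\ |x-y|<ck^{-2}\}$, then
$$\|e^{ks(x)}F\|_{\{d>t\}}\le C\,\big\|e^{ks(x)}|x-y|\,DF\big\|_{\{d>t\}} .$$

*Proof.* Work with $g_k$. Let $dV$ be the product volume, and let $\Pi$ be parallel transport from $y$ to $x$. The indefinite metric $g_k\oplus(-g_k)$ has the same connection and volume as the product metric. Its gradient is $\operatorname{grad}u=(\nabla_xu,-\nabla_yu)$, and its Laplacian is $\Box=\Delta_x-\Delta_y$.

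Under the diffeomorphism $(x,v)\mapsto(x,\exp_xv)$, the field $X=\operatorname{grad}(d^2/2)$ is minus the geodesic vector field. It therefore preserves $d$ and the Liouville measure, which we write as $J\,dV$. Put
$$Qu=J^{-1}\operatorname{div}(J\operatorname{grad}u),\qquad\mathfrak hu=\nabla_xu+\Pi\nabla_yu .$$
Then $|Xu|\le d\,|\mathfrak hu|$. In nonpositive curvature, the second variation of energy gives
$$\operatorname{Hess}(d^2/2)(V,V)\ge|V_x-\Pi V_y|^2 .$$

Let $W=\mathsf w'(d^2/2)$, where $\mathsf w$ is smooth, convex and nondecreasing. Let $u$ be real and smooth, with support as in the statement. Since $WX$ preserves $J\,dV$, integration by parts gives
$$-\int W(Qu)(Xu)J\,dV=\int\operatorname{Hess}\big(\mathsf w(d^2/2)\big)(\operatorname{grad}u,\operatorname{grad}u)J\,dV\ge\int W|\mathfrak hu|^2J\,dV .$$
By Cauchy–Schwarz,
$$\int W|\mathfrak hu|^2J\,dV\le\int Wd^2|Qu|^2J\,dV . \tag{8}$$

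Put $\varkappa=ke^{-ks(x)}$. Near any fixed $x$, the metric $\varkappa^2g_k$ is uniformly smooth in the coordinates $k(y-x)$. So on the region considered,
$$J\asymp1,\quad|\nabla^jJ|\le C\varkappa^j\ \ (j=1,2),\quad|\nabla_y\Pi|\le C\varkappa^2d,\quad d\asymp e^{ks(x)}|x-y| .$$

The field $Y=(\nabla s(x),\Pi^{-1}\nabla s(x))$ preserves $d$, and $|Yu|\le Ce^{-ks}|\mathfrak hu|$. Also
$$\Delta_{g_k}s=e^{-2ks}\big(\Delta_{\hat g}s+(n-2)k|\nabla s|^2_{\hat g}\big)\ge2e^{-2ks}.$$
Thus $\operatorname{div}Y\ge(2-Ck^2|x-y|)e^{-2ks}\ge e^{-2ks}$ for small $c$. Combine the identity $\int Wu^2\operatorname{div}Y\,dV=-2\int Wu\,Yu\,dV$ with (8). This gives
$$\int We^{-2ks}|u|^2\,dV\le C\int Wd^2|Qu|^2\,dV . \tag{9}$$
By approximation, (9) holds for complex $u\in H^2$ and $W=1_{\{d>t\}}$.

Write $g_k=e^{2\varphi}g$, and take $u=J^{-1/2}e^{-(n-2)(\varphi(x)+\varphi(y))/2}F$. We have
$$Qu=J^{-1/2}\big(\Box(J^{1/2}u)-u\,\Box J^{1/2}\big).$$
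The conformal transformation law therefore gives
$$|Qu|\le Ce^{-nks}(|DF|+k^2|F|).$$
Since $dV\asymp e^{2nks}dx\,dy$, (9) is the asserted inequality with $|DF|+k^2|F|$ in place of $|DF|$. The extra term is absorbed because $k^2|x-y|<c$. ∎

Put $\rho_0=h^\kappa$ and $K'=K^{\rho_0}$, where $\kappa$ will be decreased finitely many times. Write $\mathsf m_a(\rho)=\|K'\|_{Y_a^\rho}$.

**Proposition 11.** There is $b_6>1$ such that
$$\mathsf m_{b_6}(\rho)\lesssim\rho^{(3-n)/2-1/4}\qquad(\sqrt{\rho_0}\le\rho\le1).$$

*Proof.* Fix $1<b_5<b_4<b_3$. Apply Lemma 4 to $K'-K^{\rho/2}$ and to $K'-K$, and use (2). For any fixed $a<1$, we obtain
$$\mathsf m_{b_4}(\rho)\lesssim\exp(\rho^{-C}),\qquad\mathsf m_a(\rho)\lesssim\rho^{(3-n)/2}\qquad(2\rho_0\le\rho\le1). \tag{10}$$
Here and below, values of $\rho$ above a fixed threshold are covered by monotonicity.

Take radii $\frac12<a'<a''<a<1<R<R'<R''\le b_4$, and put
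$$\nu=\frac{S(a')-S(R)}{S(R)-S(R')} .$$
For small $\rho$, define $k\asymp|\log\rho|$ by $\rho=C_1e^{-k(S(R)-S(R'))}$, with $C_1$ large. Put $t=e^{kS(R')}$. We apply Lemma 10 to
$$F=\chi(x)\chi(y)\,\chi_0(k^2|x-y|/c)\,K' .$$
Here $\chi\in C_c^\infty(a'<|x|<R'')$ equals $1$ near $\{a''\le|x|\le R'\}$, and $\chi_0\in C_c^\infty(-1,1)$ equals $1$ near $0$. We also cut $F$ off inside $\{d<t/2\}$, which changes neither side of the inequality.

By (4), on $\operatorname{supp}F\cap\{d>t\}$ we have $x,y\in B_{R'}$ and $|x-y|\ge c\rho^{1+\nu}$. In particular, the outer edge of $\chi$ contributes nothing. Also $d>t$ on $\operatorname{supp}F\cap Y_R^\rho$. The maximum of $e^{ks}$ on $\operatorname{supp}\chi$ is at most $C\rho^{-\nu}$ times its infimum on $B_R$.

By Caccioppoli's inequality, the inner edge of $\chi$ is controlled by $\mathsf m_a(c\rho^{1+\nu})$. The edge of $\chi_0$ is controlled by $k^2\mathsf m_{R''}(ck^{-2})$. These two quantities also control the part of $Y_R^\rho$ where $F\ne K'$. The terms containing $DK'$ are at most $1$. Thus, provided $c\rho^{1+\nu}\ge2\rho_0$,
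$$\mathsf m_R(\rho)\lesssim\rho^{-\nu}\Big(\rho^{(1+\nu)(3-n)/2}+|\log\rho|^2\,\mathsf m_{R''}\big(c|\log\rho|^{-2}\big)\Big). \tag{11}$$

We use (11) twice. With $R=b_5$ and $R''=b_4$, it and (10) give
$$\mathsf m_{b_5}(\rho)\lesssim\exp(C|\log\rho|^C)$$
for $\rho$ above a fixed positive power of $h$. This range includes the logarithmic scales needed next.

Now take $R''=b_5$ and fix $R'\in(1,b_5)$. Choose $a'$ and $R=b_6$ so close to $1$ that $\nu\le1/(4n)$. The last term in parentheses in (11) is then
$$\lesssim\exp\big(C(\log|\log\rho|)^C\big)\le C\rho^{-1/8}.$$
Since $\nu(n-1)/2\le\frac18$, the proposition follows. ∎

## 7. End of the proof of Proposition 3

Let $B'$ be a concentric ball with radius in $(1,b_6)$. We shall shrink it finitely many times, keeping its radius above $1$. In this section $O(\cdot)$ is meant in the sense of $\lesssim$, and integrals use the volume of $g$.

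Put $\rho=\sqrt{\rho_0}$. Let $\chi_\rho(x,y)$ be a cutoff at scale $\rho$ that vanishes for $|x-y|\le2\rho$ and equals $1$ for $|x-y|\ge3\rho$. For $y\in B'$, define
$$\mathcal E=[L_1,\chi_\rho]K',\qquad a(y)=\int\mathcal E(x,y)\,dx,\qquad\mathsf e(y)=3\rho\int|\mathcal E(x,y)|\,dx .$$
Caccioppoli's inequality and Proposition 11 give
$$\|\mathsf e\|_{B'}\lesssim\rho\cdot\rho^{n/2}\cdot\rho^{-2}\cdot\rho^{(3-n)/2-1/4}=\rho^{1/4}.$$
For every Lipschitz function $u$,
$$\Big|\int\mathcal E(x,y)u(x)\,dx-a(y)u(y)\Big|\le\mathsf e(y)\operatorname{Lip}\big(u;B(y,3\rho)\big). \tag{12}$$

**Transfer of solutions.** Since $r_0$ is small, $L_1$ has solutions $u_0,\dots,u_n$ on $B_2$ that are $C^{1,1/2}$-close to $1,x_1,\dots,x_n$. Let $\zeta(x)$ vanish near $\overline{B'}$ and equal $1$ outside a compact subset of $B_{b_6}$. Define
$$Tu_i(y)=\int([L_1,\zeta]K')\,u_i\,dx=-\int K'\,[L_1,\zeta]u_i\,dx .$$
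Then $\|Tu_i\|\lesssim1$ by Proposition 11, and $\|L_2Tu_i\|\lesssim h$. Green's formula gives
$$Tu_i-\int\mathcal Eu_i\,dx=-\int(\zeta-\chi_\rho)(L_1K')u_i\,dx=O(h)\quad\text{in }L^2(B').$$

Correct $Tu_i$ by $O(h)$ in $L^2$, using $G_2$, to an exact solution $v_i$ of $L_2$ on $B'$. After shrinking $B'$, interior estimates and (12) give
$$\|v_i\|_{C^{1,1/2}}\lesssim1,\qquad\|v_i-au_i\|\lesssim\rho^{1/4}. \tag{13}$$
For $y\in B_{1/8}$ we have $K'=K=G_1+O(h)$ in $L^2$. Green's representation formula therefore gives
$$\|v_0-u_0\|_{B_{1/8}}\lesssim h . \tag{14}$$

**The multiplier is close to one.** Put $w_i=u_i/u_0$, $a_0=v_0/u_0$ and $e_i=v_i-v_0w_i$. By (13) and interpolation, $e_i=O(\rho^c)$ in $C^1$. The equations imply
$$\operatorname{div}(u_0^2\nabla w_i)=0,\qquad\operatorname{div}(v_0\nabla v_i-v_i\nabla v_0)=0 .$$
Hence
$$u_0^2\langle\nabla(a_0^2),\nabla w_i\rangle=-\operatorname{div}(v_0\nabla e_i-e_i\nabla v_0).$$
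The left side is $O(1)$ in $C^{1/2}$, and the right side is $O(\rho^c)$ in $H^{-1}$. By interpolation, both are uniformly $O(\rho^c)$ on a smaller $B'$, with a smaller $c$.

The Jacobian matrix of $(w_1,\dots,w_n)$ is close to the identity, so $\nabla(a_0^2)=O(\rho^c)$. By (14) and continuity, $a_0=1+O(\rho^c)$ uniformly on $B'$. Using (13) and interpolation again,
$$\|a-1\|_{B'}+\|v_0-u_0\|_{C^1(B')}\lesssim\rho^c .$$
Since $(q_2-q_1)u_0=L_2(u_0-v_0)$, we conclude that
$$\|q_1-q_2\|_{H^{-1}(B')}\lesssim\rho^c . \tag{15}$$

**Recovery of property 3.** By the Dirichlet condition, for almost every $y\in B'$,
$$\chi_\rho K'(\cdot,y)=G_1\big(\mathcal E+\chi_\rho L_1K'\big)(\cdot,y).$$
Pair this with $\phi\in L^2(\Omega_*)$ vanishing on $B(y,\rho')$, where $6\rho\le\rho'\le1$. Apply (12) to $u=G_1\phi$ and use (1). This gives
$$\|(K'-G_1)(\cdot,y)\|_{\Omega_*\setminus B(y,\rho')}\lesssim(\rho')^{-n}\big(\mathsf e(y)+|a(y)-1|\big)+\|L_1K'(\cdot,y)\| .$$
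The right side is $O((\rho')^{-n}\rho^c)$ in $L^2(B')$. The argument of this section with the variables exchanged gives the same bound for $K'-G_2$.

Take $\rho'=h^\theta$, with $\theta>0$ so small that $(\rho')^{-n}\rho^c\le h^{2\theta}$. Write $B'=B_{1+\delta}$, undo the scaling, and choose $A$ large. Then $K'$ restricts to an $h^\theta$-kernel over $B'$, and (15) gives the bound on $q_1-q_2$. This proves Proposition 3, and hence Theorem 1. ∎

## 8. Proof of Theorem 2

We expand the transfer operator into a differential operator and adapt the classical analysis of symmetries of the Laplacian [E].

Take $\Gamma_0\supset\mathcal K\cap\partial\Omega$ and $\Omega_*\subset\Omega\cup\mathcal W$. Cover $\mathcal K$ by finitely many chains as in §2. Every kernel that occurs is an $h$-kernel with $N^{-1}\le h\le N^{-\sigma}$, where $\sigma$ does not depend on $m$.

For distributions, write $u\equiv0$ if $u=O(N^{-2\alpha})$ in $H^{-l}_{\rm loc}$ for some $l$ independent of $m$ and of the potentials. For differential operators, use this notation coefficientwise. We shall differentiate, and multiply by derivatives of $q_j$, a number of times that is independent of $m$. For large $m$, these operations preserve $\equiv$.

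**Taylor expansion.** Call an integral operator *thin* if, up to an error $O(N^{-\infty})$ in $L^1_{\rm loc}$, its kernel is supported within $CN^{-\sigma}$ of the diagonal and is $O(N^C)$ in $L^1_{\rm loc}$. Expand its argument by Taylor's formula to order $m_0$, where $\sigma m_0\ge C+2\alpha$. This replaces a thin operator $V$ by a differential operator $V^\sharp$ with $L^1_{\rm loc}$ coefficients, and $(V-V^\sharp)u\equiv0$ for test functions $u$ bounded in $C^{m_0+1}$.

Given one of our $h$-kernels over $B$, cut it off between distances $2h$ and $3h$ from the diagonal. Regard the result as an operator $\tilde K$ on $B$, from the variable $x$ to the variable $y$. The operators $T=\tilde KL_1$ and $U=L_2\tilde K$ are thin, and $L_2T=UL_1$. Testing on cut-off monomials gives
$$L_2T^\sharp\equiv U^\sharp L_1 .$$
Removing traces successively from the top order, we can write uniquely
$$T^\sharp=T'+VL_1,\qquad T'=\sum_jt_j\cdot\nabla^j ,$$
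where $V$ is a differential operator and $t_j$ is a trace-free symmetric $j$-tensor. Then
$$L_2T'\equiv U'L_1,\qquad U'=U^\sharp-L_2V . \tag{16}$$

We claim that $T'\equiv I$ on every ball of each chain.

On $B^0$, the operator $\tilde K$ differs from $G_1$ by a thin operator. Since $G_1L_1=I$ on test functions, the claim holds there. In passing from $B$ to $(1+\delta)B$, the operator $\tilde K$ changes on $\frac18B$ only by a thin operator. There $T^\sharp$ changes, modulo $\equiv$, by a left multiple of $L_1$, so $T'$ is unchanged. It remains to show that if $T'\equiv I$ on a nonempty open subset of a ball, then $T'\equiv I$ on that ball.

**Propagation.** Suppose that $t_i\equiv0$ for $i>j$. Compare symbols in (16), starting from the top order. Modulo $\equiv$, the operator $U'$ has order at most $j$ and principal symbol $t_j$. The terms of order $j+1$ then show that the trace-free symmetric part of $\nabla t_j$ is $\equiv0$. This is the conformal Killing equation.

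In $\mathbb R^n$ with $n\ge3$, trace-free conformal Killing tensors of rank $j$ are polynomials of degree at most $2j$ [E]. So the flat conformal Killing operator is injective on homogeneous polynomial tensors of degree $2j+1$. Differentiating our equation $2j$ times therefore expresses all derivatives of $t_j$ of order $2j+1$ as smooth linear combinations of lower derivatives, modulo $\equiv$.

The vector $w$ of derivatives of order at most $2j$ thus satisfies $\partial_iw\equiv A_iw$, with smooth matrices $A_i$ depending only on $g$. Multiply by the inverse fundamental matrix in the direction $x_i$ and integrate. This propagates $w\equiv0$ along coordinate boxes, from the open subset to the whole ball.

Hence $t_j\equiv0$ if $j\ge1$. For $j=0$, the same argument applies to $t_0-1$. Descending induction proves the claim.

Now (16) reads $L_2\equiv U'L_1$. Comparing symbols gives $U'\equiv I$, and then $q_1\equiv q_2$ near $\mathcal K$. For a cutoff $\chi$ equal to $1$ on $\mathcal K$, and $m\ge l+n+2$,
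$$\|\chi(q_1-q_2)\|_{L^\infty}\le C\|\chi(q_1-q_2)\|_{H^{-l}}^{1/2}\|\chi(q_1-q_2)\|_{H^m}^{1/2}\le CN^{-\alpha}.\qquad∎$$
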